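\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\W}{\mathbb W}
\renewcommand{\L}{\mathscr L}
\newcommand{\PO}{\mathscr P_O}
\renewcommand{\d}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\1}{\mathbf 1}
\newcommand{\vv}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\pp}{\partial}
\newcommand{\nn}{\nabla}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}
\allowdisplaybreaks

\title{\bf Killed Distribution Dependent SDE with Degenerate Noise and the Vlasov--Poisson System with Absorbing Boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

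\begin{document}
\maketitle

\begin{abstract}
We study killed distribution dependent SDEs with no non-degeneracy condition on the noise, which may even vanish. In a domain with a uniform exterior cone, we prove uniqueness and H\"older stability of solutions with bounded density, for log-Lipschitz drift and Lipschitz distribution dependent noise. The main tool is an estimate on paths that graze the boundary. We obtain:

1) global existence and uniqueness for the three-dimensional Vlasov--Poisson and Vlasov--Poisson--Fokker--Planck systems with absorbing boundary, in every bounded $C^3$ domain, convex or not, for large data and either sign of the force;

2) well-posedness and quantitative propagation of chaos for regular coefficients that may depend on the surviving mass.

\noindent Uniqueness can fail if the initial density is only in $L^p$ for all $p<\infty$, or if the boundary is only H\"older continuous of every order less than one.
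\end{abstract}

\noindent AMS subject Classification: 60H10, 35Q83, 35Q84, 60K35.\\
\noindent Keywords: Killed distribution dependent SDE, degenerate noise, Vlasov--Poisson system, absorbing boundary, propagation of chaos.

\section{Introduction}

A killed distribution dependent SDE models a population in which individuals are removed on leaving a domain and only the survivors interact. Wang \cite{W} used this equation to characterize nonlinear Dirichlet problems and proved its well-posedness in three situations. In all three, as in the related works \cite{CF,HL,TN}, the noise is non-degenerate at least in the direction normal to the boundary. Then, once one of two nearby paths is killed, the other is very likely to be killed soon.

This mechanism is absent for transport equations, and for kinetic equations, where the noise acts on the velocity and the wall acts on the position. A path may graze the boundary and return to the interior while its neighbour is killed. The basic example is the Vlasov--Poisson system with an absorbing wall. In $\R^3$ without a wall, global well-posedness is classical \cite{Pf,LP,Lo}. With a wall, weak solutions exist \cite{BA,We,Ca}, and well-posedness has been obtained through regularity estimates in a half-space, an interval and convex domains \cite{Gu,GSZ,Hw}. In a non-convex domain, grazing paths carry discontinuities into the interior, and we know of no earlier general uniqueness theorem. In this paper we remove the non-degeneracy condition and, as an application, solve this problem.

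Let $O\subsetneq\R^d$ be a non-empty open set, let $\PO$ be the set of sub-probability measures on $O$, and fix $T>0$. For measurable maps
$$b:[0,T]\times\R^d\times\PO\to\R^d,\qquad \si:[0,T]\times\R^d\times\PO\to\R^d\otimes\R^m,$$
consider
\begin{equation}\label{E1}
\d X_t=\1_{\{t<\tau(X)\}}\big\{b_t(X_t,\L^O_{X_t})\d t+\si_t(X_t,\L^O_{X_t})\d W_t\big\},\quad t\in[0,T].
\end{equation}
Here $W$ is an $m$-dimensional Brownian motion for a filtration $(\mathscr F_t)$ satisfying the usual conditions, $\tau(X):=\inf\{t\in[0,T]:X_t\notin O\}$ with $\inf\emptyset=\infty$, and $\L^O_\xi:=\P(\xi\in O\cap\cdot)$ is the $O$-distribution of $\xi$. For the nonlinear Dirichlet problem solved by $\L^O_{X_t}$, see \cite[Remark 1.1]{W}.

Fix $k>l\ge0$ and write $\jb x:=(1+|x|^2)^{1/2}$. For a measure $\mu$ on $\R^d$, let $\|\mu\|_{k,\infty}$ be the essential supremum of $\jb x^k\frac{\d\mu}{\d x}$, with value $\infty$ if $\mu$ has no density. Let
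$$\PO^k:=\{\mu\in\PO:\|\mu\|_{k,\infty}<\infty\}.$$
Denote by $\mathscr T(z,r)$ the set of $1$-Lipschitz functions on $\R^d$ vanishing outside the open ball $B(z,r)$. We use two distances:
\begin{align*}
\W(\mu,\nu)&:=\sup\big\{|\mu(\phi)-\nu(\phi)|:\ |\phi|\le1,\ \phi\text{ is $1$-Lipschitz}\big\},\\
\|\mu-\nu\|_*&:=\sup\big\{\jb z^lr^{-d}|\mu(\phi)-\nu(\phi)|:\ z\in\R^d,\ r\in(0,1],\ \phi\in\mathscr T(z,r)\big\}.
\end{align*}
The test functions need not vanish on $\pp O$.

\begin{defn}
A solution of \eqref{E1} is a continuous adapted $\bar O$-valued process for which the integrated equation makes sense and holds a.s. For a weak solution, the filtered space and $W$ are part of the solution. A (weak) solution has \emph{bounded density} if $\sup_{t\in[0,T]}\|\L^O_{X_t}\|_{k,\infty}<\infty$.
\end{defn}

\paragraph{Remark 1.1.} (1) Add a point $\dagger$ to $O$ at distance $1$ from every other point, and use the distance $2\wedge|x-y|$ on $O$. By Kantorovich duality, $\W$ is the $L^1$ Wasserstein distance on $O\cup\{\dagger\}$, the missing mass being placed at $\dagger$. If $l>d$, a partition of unity gives $\W(\mu,\nu)\le c\|\mu-\nu\|_*$.

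(2) Since $|\phi|\le r$ for $\phi\in\mathscr T(z,r)$,
\begin{equation}\label{F1}
\jb z^lr^{-d}|\mu(\phi)|\le c\,r\jb z^{l-k}\|\mu\|_{k,\infty},\quad \phi\in\mathscr T(z,r),\ r\in(0,1].
\end{equation}
By \eqref{F1} and the Arzel\`a--Ascoli theorem, $\|\cdot\|_*$ metrizes weak-$*$ convergence of densities on $\{\mu\in\PO:\|\mu\|_{k,\infty}\le R\}$, and this set is compact. On this set it suffices to test convergence against $C_c(O)$. So, if $X$ is a continuous process stopped at $\pp O$ and $\|\L^O_{X_t}\|_{k,\infty}$ is bounded, then $t\mapsto\L^O_{X_t}$ is $\|\cdot\|_*$-continuous.

\medskip
Let $\psi(r):=r\log(\e+r^{-1})$ with $\psi(0)=0$; this function is increasing and concave. For matrices, $\|\cdot\|$ is the Hilbert--Schmidt norm. We use the following assumptions.

\begin{enumerate}
\item[{\bf(H)}] There exists $\kappa\in(0,1)$ such that for each $\xi\in\pp O$ there is a unit vector $\omega$ with
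$$B(\xi+\varrho\omega,\kappa\varrho)\cap O=\emptyset,\quad \varrho\in(0,\kappa].$$
\item[$(A_1)$] For every $R>0$ there exists $K_R\ge1$ such that for all $t,x,y$ and all $\mu,\nu\in\PO$ with $\|\mu\|_{k,\infty}\vee\|\nu\|_{k,\infty}\le R$,
\begin{align*}
&|b_t(x,\mu)-b_t(y,\nu)|\le K_R\,\psi\big(|x-y|+\|\mu-\nu\|_*\big),\\
&\|\si_t(x,\mu)-\si_t(y,\nu)\|\le K_R\big(|x-y|+\|\mu-\nu\|_*\big),\\
&|b_t(0,\mu)|+\|\si_t(0,\mu)\|\le K_R.
\end{align*}
\item[$(A_2)$] For every $R>0$ there exists $K'=K'_R$ such that, whenever $\|\mu\|_{k,\infty}\le R$, the functions $b=b_t(\cdot,\mu)$ and $\si=\si_t(\cdot,\mu)$ satisfy, with weak derivatives,
\begin{equation}\label{A2}
|b(x)|+\|\si(x)\|\le K'\jb x,\quad {\rm div}\,b\ge-K',\quad \|\nn\si\|+(1+\|\si\|)\|\nn^2\si\|\le K'.
\end{equation}
\end{enumerate}
Condition {\bf(H)} holds for convex domains, for bounded Lipschitz domains, and for their products with Euclidean spaces.

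\begin{thm}\label{T1} Assume {\bf(H)} and $(A_1)$.
\begin{enumerate}
\item[$(1)$] For every $R>0$ there exist $c,\theta>0$ with the following property. If the $O$-distributions $\mu_t,\nu_t$ of two weak solutions of \eqref{E1} satisfy $\|\mu_t\|_{k,\infty}\vee\|\nu_t\|_{k,\infty}\le R$ on $[0,T]$, then
\begin{equation}\label{ST}
\sup_{t\in[0,T]}\|\mu_t-\nu_t\|_*\le c\,\W(\mu_0,\nu_0)^\theta.
\end{equation}
Pathwise uniqueness and uniqueness in law hold among solutions with bounded density.
\item[$(2)$] Assume also $(A_2)$, and let $X_0$ be $\mathscr F_0$-measurable with values in $\bar O$ and $\L^O_{X_0}\in\PO^k$. Either \eqref{E1} has a solution with bounded density on $[0,T]$, or it has a solution on some $[0,T^*)$, $0<T^*\le T$, such that $\|\L^O_{X_t}\|_{k,\infty}$ is locally bounded and tends to $\infty$ as $t\uparrow T^*$. The first case occurs if $K'_R$ is bounded in $R$.
\end{enumerate}
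\end{thm}

We prove Theorem \ref{T1} in Section 2, and then apply it in two situations:
\begin{enumerate}
\item The singular case of the Vlasov--Poisson(--Fokker--Planck) system, where we prove global well-posedness in every bounded $C^3$ domain of $\R^3$ (Theorem \ref{T3});
\item The Lipschitz case, where we prove well-posedness and propagation of chaos (Theorem \ref{T4}).
\end{enumerate}

\paragraph{Remark 1.2.} (1) The coefficients may depend on the surviving mass $\mu(O)$, which is not Lipschitz for the Wasserstein distances in \cite{W}. On the other hand, \cite{W} allows singular initial distributions and gives Lipschitz stability, so Theorem \ref{T1} does not contain its results. Section 4.2 shows that without non-degeneracy our restrictions on the density and on the boundary are close to necessary.

(2) The proof shows that the paths whose survival can be changed by a perturbation of size $\vv$ carry no more mass in any ball than a layer of width $\vv$. The reason is that shifting such a path along an exterior cone pushes it well outside $O$. Cone conditions were used to bound the volume of layers around nonlocal fronts in \cite{BCLM}, and thin layers control discontinuous interaction kernels in \cite{CCHS}. The treatment of log-Lipschitz fields by an exponent that decays in time goes back to Yudovich \cite{Yu}. The norm $\|\cdot\|_*$ is a relative of the negative order Besov norms used by Vishik \cite{Vi}.

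\section{Grazing paths and proof of Theorem \ref{T1}}

We first study the classical SDE on $\R^d$, without killing,
\begin{equation}\label{EM}
\d X_t=b_t(X_t)\d t+\si_t(X_t)\d W_t,\quad t\in[0,T],
\end{equation}
where for some $K\ge1$,
\begin{equation}\label{L}
\begin{split}
&|b_t(x)-b_t(y)|\le K\psi(|x-y|),\quad \|\si_t(x)-\si_t(y)\|\le K|x-y|,\\
&|b_t(0)|+\|\si_t(0)\|\le K.
\end{split}
\end{equation}
The coefficients have linear growth, and pathwise uniqueness follows from Bihari's inequality. Thus \eqref{EM} is strongly well-posed from every initial time, and the solution is a jointly measurable function of the initial point and the later Brownian increments \cite{Ka}. We call
$$\mu_t:=\P(t<\tau(X),\,X_t\in\cdot)$$
its \emph{killed law}. We assume {\bf(H)} throughout. Constants $c$ may change from line to line and may depend on $d,k,l,\kappa,T$.

\subsection{Grazing paths}

For a positive, continuous, non-decreasing function $\delta=(\delta_s)_{s\le t}$, define
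$$U_t(\delta):=\big\{X_0\in O;\ \dist(X_s,O)\le\delta_s\text{ for all }s\le t;\ \dist(X_s,O^c)\le\delta_s\text{ for some }s\le t\big\}.$$
This event increases with $\delta$. For any continuous process $Y$,
\begin{equation}\label{OB}
\big\{X_0\in O,\ |X_s-Y_s|\le\delta_s\text{ on }[0,t],\ \1_{\{t<\tau(X)\}}\ne\1_{\{t<\tau(Y)\}}\big\}\subset U_t(\delta).
\end{equation}

\begin{lem}\label{L1}
Assume \eqref{L} and $\sup_{s\le T}\|\mu_s\|_{k,\infty}\le R$. For every $M\ge1$ there exist $\lambda,c>0$, depending on $K,R,M$, such that for all $\vv\in(0,\e^{-1}]$, $t\in[0,T]$, $z\in\R^d$ and $r\in[\vv,1]$, with $\delta_s:=\vv^{1+\lambda(t-s)}$,
$$\P\big(U_t(\delta),\ X_t\in B(z,2r)\big)\le c\,\vv\,r^{d-1}\jb z^{-k}+c\,\vv^M.$$
\end{lem}

\begin{proof}
Let $L:=\log\vv^{-1}\ge1$.

(a) Estimates on the flow. Fix $s\in[0,t]$ and let $(X^x_u)_{u\ge s}$ solve \eqref{EM} with $X^x_s=x$. Put $Z:=X^y-X^x$ and $p:=(2M+2)L$. While $|Z_u|\ge\vv$, the drift of $Z$ is at most $2KL|Z_u|$ and its diffusion coefficient is at most $K|Z_u|$. By It\^o's formula there exists $c_1=c_1(K,M)$ such that
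$$\e^{-c_1pL(u-s)}\jb{X^x_u}^p\quad\text{and}\quad \e^{-c_1pL(u-s)}|Z_u|^{-p}$$
are supermartingales, the second one being stopped when $|Z_u|\le4r$. Set $a:=\e^{1+c_1L(t-s)}$. Since $\e^{-p}=\vv^{2M+2}$, Markov's inequality gives
\begin{align}
&\P\big(\jb{X^x_t}>a\jb x\big)\le\vv^{2M+2},\label{P1}\\
&\P\big(|X^x_t-X^y_t|\le4r\big)\le\vv^{2M+2}\quad\text{if }|x-y|\ge4ar.\label{P2}
\end{align}
We now fix $\lambda:=c_1(d+k)+1$.

Next, let $h:=c_2/L$ with $c_2\in(0,1]$ to be chosen, and let $\varrho:=|x-y|\ge\vv^{1+\lambda T}$. Until $|Z_u-(y-x)|$ reaches $\kappa\varrho/4$ we have $|Z_u|\le2\varrho$. So the drift of $Z$ is at most $2K(2+\lambda T)L\varrho$, and its diffusion coefficient is at most $2K\varrho$. For small $c_2$, the drift contributes at most $\kappa\varrho/8$ during a time $h$. By the exponential martingale inequality for each coordinate, the martingale part reaches $\kappa\varrho/8$ in this time with probability at most $2d\exp[-\kappa^2L/(512dK^2c_2)]$. Thus we may fix $c_2=c_2(K,M)$ such that
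\begin{equation}\label{P3}
\P\Big(\sup_{s\le u\le(s+h)\wedge t}|X^y_u-X^x_u-(y-x)|>\frac{\kappa\varrho}4\Big)\le2d\,\vv^{M+2+\lambda T}.
\end{equation}

(b) Reduction to short time intervals. Let $S$ be a finite $\frac\kappa2$-net of the unit sphere. By {\bf(H)}, $\pp O$ is covered by the closed sets
$$\Gamma_\omega:=\big\{\xi\in\pp O:\ B(\xi+\varrho\omega,\kappa\varrho/2)\cap O=\emptyset\text{ for all }\varrho\in(0,\kappa]\big\},\quad\omega\in S.$$
Cover $[0,t]$ by the intervals $I_j:=[s_j,t-jh]$, where $s_j:=(t-(j+1)h)^+$ and $0\le j\le t/h$. Let $\bar\delta_j:=\vv^{1+\lambda jh}$ be the maximum of $\delta$ on $I_j$. Using the solutions $X^x$ started at time $s_j$, define the random set
$$A_{j,\omega}:=\Big\{x:\ X^x_t\in B(z,2r),\ \max_{u\in I_j}\dist(X^x_u,O)\le\bar\delta_j,\ \min_{u\in I_j}\dist(X^x_u,\Gamma_\omega)\le\bar\delta_j\Big\}.$$
On $U_t(\delta)$, let $u_*$ be the first time $u$ at which $\dist(X_u,O^c)\le\delta_u$. Then $X$ stays in $O$ on $[0,u_*]$, and $\dist(X_{u_*},\pp O)\le\delta_{u_*}$. If $u_*\in I_j$, it follows that $s_j<\tau(X)$ and $X_{s_j}\in A_{j,\omega}$ for some $\omega\in S$. Since $A_{j,\omega}$ depends only on the Brownian increments after $s_j$,
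\begin{equation}\label{RED}
\P\big(U_t(\delta),\ X_t\in B(z,2r)\big)\le\sum_{j,\omega}\E\,\mu_{s_j}(A_{j,\omega}).
\end{equation}

(c) Disjoint translates. Fix $j,\omega$, let $a$ be as in (a) for $s=s_j$, and let $\varrho_0:=12\bar\delta_j/\kappa$. Call $x$ \emph{regular} if $\jb{X^x_t}\le a\jb x$ and
$$\sup_{u\in I_j}|X^{x+\varrho\omega}_u-X^x_u-\varrho\omega|\le\frac{\kappa\varrho}4\quad\text{for all }\varrho\in\{\varrho_0,2\varrho_0,\dots\}\cap(0,\kappa].$$
There are at most $\vv^{-1-\lambda T}$ such values of $\varrho$. By \eqref{P1} and \eqref{P3}, each $x$ fails to be regular with probability at most $c\vv^{M+1}$. Hence the set $A'$ of regular points of $A_{j,\omega}$ satisfies
\begin{equation}\label{IRR}
\E\,\mu_{s_j}(A_{j,\omega}\setminus A')\le c\,\vv^{M+1}.
\end{equation}

Let $x\in A'$, and choose $u\in I_j$ and $\xi\in\Gamma_\omega$ with $|X^x_u-\xi|\le\bar\delta_j$. For $\varrho$ as above, $X^{x+\varrho\omega}_u$ is within $\bar\delta_j+\kappa\varrho/4$ of $\xi+\varrho\omega$. Therefore
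$$\dist(X^{x+\varrho\omega}_u,O)\ge\frac{\kappa\varrho}4-\bar\delta_j\ge2\bar\delta_j,$$
and so $x+\varrho\omega\notin A_{j,\omega}$. This shows that the sets $A'+i\varrho_0\omega$, for integers $0\le i\le\kappa r/\varrho_0$, are pairwise disjoint. There are at least $\kappa r/\varrho_0$ of them. For any $y$, the corresponding translates of $A'\cap B(y,4ar)$ lie in $B(y,5ar)$. Consequently,
\begin{equation}\label{VOL}
{\rm Leb}\big(A'\cap B(y,4ar)\big)\le c\,a^d\,\bar\delta_j\,r^{d-1},\quad y\in\R^d.
\end{equation}
For $x\in A'$ we have $\jb z\le3\jb{X^x_t}\le3a\jb x$, so the density of $\mu_{s_j}$ on $A'$ is at most $R(3a)^k\jb z^{-k}$. Moreover, $a\le\e^{1+c_1}\vv^{-c_1jh}$, and the choice of $\lambda$ gives $a^{d+k}\bar\delta_j\le c\vv^{1+jh}=c\vv\e^{-c_2j}$. Thus
$$\sup_y\mu_{s_j}\big(A'\cap B(y,4ar)\big)\le\Theta_j:=c\,\e^{-c_2j}\,\vv\,r^{d-1}\jb z^{-k}.$$

(d) Conclusion. Let
$$Q:=(\mu_{s_j}\otimes\mu_{s_j})\big\{(x,y):\ |x-y|\ge4ar,\ |X^x_t-X^y_t|\le4r\big\}.$$
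By \eqref{P2}, $\E Q\le\vv^{2M+2}$. Any $x,y\in A'$ satisfy $|X^x_t-X^y_t|\le4r$, so
$$\mu_{s_j}(A')^2\le\Theta_j\,\mu_{s_j}(A')+Q.$$
Hence $\mu_{s_j}(A')\le\Theta_j+\sqrt Q$. Together with \eqref{IRR}, this gives $\E\mu_{s_j}(A_{j,\omega})\le\Theta_j+c\vv^{M+1}$. There are at most $1+TL/c_2\le c/\vv$ values of $j$, so the assertion follows from \eqref{RED}.
\end{proof}

\subsection{Comparison of two killed SDEs}

For $\Lambda\ge1$ and $\vv\in(0,1)$, let
$$\vv_t:=\vv^{\exp(-\Lambda t)},\qquad L_t:=\log\vv_t^{-1}.$$
We always take $\vv$ so small that $L_T\ge1$. Note that
\begin{equation}\label{EPS}
\frac{\d\vv_t}{\d t}=\Lambda L_t\vv_t,\qquad\vv_s\le\vv_t^{1+\Lambda(t-s)},\quad s\le t.
\end{equation}

\begin{lem}\label{L2}
Let $C,M\ge1$ and $\Lambda\ge4C(1+M)$. The following holds for all $\vv$ below a positive constant depending on $M,\Lambda,T$. Let $\d Z_s=\alpha_s\d s+\beta_s\d W_s$ be an It\^o process with $|Z_0|\le\vv/2$, and let $\eta:=\inf\{s:|Z_s|\ge\vv_s\}$. Suppose that for a stopping time $\vartheta$ and a measurable process $\Xi\ge0$,
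$$|\alpha_s|\le C\vv_sL_s+\Xi_s,\qquad\|\beta_s\|^2\le C\vv_s^2+\Xi_s,\qquad s<\eta\wedge\vartheta.$$
Then
$$\P(\eta\le t\wedge\vartheta)\le\vv_t^M+\vv^{-3}\,\E\int_0^t\Xi_s\d s,\quad t\in[0,T].$$
\end{lem}

\begin{proof}
Fix $t$, and let $q_s:=|Z_s|/\vv_s$ and $p:=2ML_t$. Then $2\le p\le2ML_s$ for $s\le t$. By \eqref{EPS} and It\^o's formula, before $t\wedge\eta\wedge\vartheta$ the drift of $q_s^p$ is at most
$$pL_sq_s^{p-2}\big\{C(1+M)-\Lambda q_s^2\big\}+p^2\vv^{-2}\Xi_s.$$
The first term is non-positive if $q_s\ge\frac12$, and at most $2^{-p}p\Lambda L_s$ otherwise. Since $\int_0^t\Lambda L_s\d s\le L_0\le\e^{\Lambda T}L_t$,
$$\P(\eta\le t\wedge\vartheta)\le\E q_{t\wedge\eta\wedge\vartheta}^p\le2^{-p}\big(1+p\,\e^{\Lambda T}L_t\big)+p^2\vv^{-2}\,\E\int_0^t\Xi_s\d s.$$
Now $2^{-p}=\vv_t^{M\log4}$ with $\log4>1$, and $p^2\le\vv^{-1}$ for small $\vv$. This proves the assertion.
\end{proof}

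\begin{lem}\label{L3}
For $K\ge1$ and $R>0$ there exist $A\ge2$, $M,\Lambda\ge1$ and $\vv_*\in(0,1)$ with the following property. For $i=1,2$, let $(b^i,\si^i)$ satisfy \eqref{L}, and let $\mu^i$ be an associated killed law with $\sup_{s\le T}\|\mu^i_s\|_{k,\infty}\le R$. If $\vv\le\vv_*$, $t\in[0,T]$, $\W(\mu^1_0,\mu^2_0)\le\vv^{M+1}$ and
$$\|b^1_s-b^2_s\|_\infty\le K\psi(A\vv_s),\qquad\|\si^1_s-\si^2_s\|_\infty\le KA\vv_s,\qquad s<t,$$
then $\|\mu^1_t-\mu^2_t\|_*\le\frac12A\vv_t$.
\end{lem}

\begin{proof}
Let $M:=d+l/(k-l)$, and let $\lambda$ be given by Lemma \ref{L1}. For $A\ge2$, to be fixed at the end, take
$$C:=K^2(1+A)^2,\qquad\Lambda:=\lambda\vee\{4C(1+M)\},$$
and take $\vv_*$ from Lemma \ref{L2}. The constants $c$ below do not depend on $A$ or $\Lambda$.

Realize the two solutions $X^1,X^2$ of \eqref{EM} with the same Brownian motion and with an optimal coupling of the initial values as in Remark 1.1(1), representing $\dagger$ by a point of $\pp O$. Let
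$$\Omega_0:=\{X^1_0,X^2_0\in O,\ |X^1_0-X^2_0|\le\vv/2\}.$$
Outside an event of probability $2\vv^M$, either $\Omega_0$ occurs or both processes are killed at time $0$. The process $Z:=\1_{\Omega_0}(X^1-X^2)$ satisfies the conditions of Lemma \ref{L2} with $\vartheta=t$ and $\Xi=0$. So $\P(\eta\le t)\le\vv_t^M$.

Let $\phi\in\mathscr T(z,r)$ with $r\le1$. We claim that
\begin{equation}\label{CL}
\jb z^lr^{-d}|\mu^1_t(\phi)-\mu^2_t(\phi)|\le c\,\vv_t.
\end{equation}
If $r<\vv_t$ or $\jb z^{l-k}<\vv_t$, this follows from \eqref{F1}. Otherwise, let $U$ be the event $U_t(\delta)$ for $X^1$ and $\delta_s=\vv_t^{1+\lambda(t-s)}$. By \eqref{OB} and \eqref{EPS}, on $\Omega_0\cap\{\eta>t\}$ we have
$$\big|\phi(X^1_t)\1_{\{t<\tau(X^1)\}}-\phi(X^2_t)\1_{\{t<\tau(X^2)\}}\big|\le\big(\vv_t\1_{\{t<\tau(X^1)\}}+r\1_U\big)\1_{B(z,2r)}(X^1_t).$$
The density bound and Lemma \ref{L1}, with $\vv_t$ in place of $\vv$, give
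$$|\mu^1_t(\phi)-\mu^2_t(\phi)|\le c\,\vv_tr^d\jb z^{-k}+c\,r\vv_t^M.$$
Since $\jb z^lr^{1-d}\le\vv_t^{1-M}$, this proves \eqref{CL}. It remains to take $A:=2(c\vee1)$ with $c$ from \eqref{CL}.
\end{proof}

For existence we also need a standard density estimate.

\begin{lem}\label{L4}
Assume \eqref{L}, and assume that $b_t,\si_t$ satisfy \eqref{A2} for every $t$. Then there exists $c=c(K')$ such that
$$\|\mu_t\|_{k,\infty}\le\big\|\P(X_0\in O,\,X_t\in\cdot)\big\|_{k,\infty}\le\e^{ct}\|\mu_0\|_{k,\infty}.$$
\end{lem}

\begin{proof}
Mollification in $x$ preserves \eqref{A2} up to a change of $K'$. The mollified coefficients converge uniformly, so the solutions converge in probability by Lemma \ref{L2}. We may thus assume that all spatial derivatives of positive order of $b$ and $\si$ are bounded.

Let $w:=\jb\cdot^{-k}$, and let $\mathcal A_s$ be the generator of \eqref{EM}. By \eqref{A2},
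$$\mathcal A_s^*w=\frac12\sum_{i,j}\pp_i\pp_j\{(\si_s\si_s^*)_{ij}w\}-{\rm div}(b_sw)\le cw.$$
For $0\le f\in C_c^\infty(\R^d)$, the function $u_s(x):=\E[f(X_t)|X_s=x]$ solves $\pp_su_s+\mathcal A_su_s=0$. By the moment bounds for the derivatives of the flow and for $\jb{X_t}^{-1}$, this function and its first two derivatives decay faster than any power of $|x|$. Integration by parts gives $\frac{\d}{\d s}\int wu_s\ge-c\int wu_s$. Hence $\mu_0(u_0)\le\e^{ct}\|\mu_0\|_{k,\infty}\int wf$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
(a) Uniqueness and \eqref{ST}. A solution with $O$-distributions $\mu_t$ is the solution of \eqref{EM} with coefficients $b_t(\cdot,\mu_t),\si_t(\cdot,\mu_t)$, stopped at $\tau(X)$. These coefficients satisfy \eqref{L} with $K=K_R$. Take the constants of Lemma \ref{L3}, and suppose that $\W(\mu_0,\nu_0)\le\vv^{M+1}$ for some $\vv\le\vv_*$.

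By Remark 1.1(2), $\|\mu_t-\nu_t\|_*$ is continuous in $t$. If there were a first time $t$ with $\|\mu_t-\nu_t\|_*\ge A\vv_t$, then $(A_1)$ and Lemma \ref{L3} would give $\|\mu_t-\nu_t\|_*\le\frac12A\vv_t$, a contradiction. So
$$\sup_{t\le T}\|\mu_t-\nu_t\|_*\le A\vv^{\exp(-\Lambda T)}.$$
This proves \eqref{ST} with $\theta=\e^{-\Lambda T}/(M+1)$ when $\W(\mu_0,\nu_0)\le\vv_*^{M+1}$. In the other case \eqref{ST} follows from \eqref{F1}. In particular, $\mu_0=\nu_0$ implies $\mu=\nu$, and the uniqueness for \eqref{E1} follows from that for \eqref{EM}.

(b) Existence. Let $R\ge2\|\L^O_{X_0}\|_{k,\infty}$, and choose $T_0\in(0,T]$ with $\e^{c(K'_R)T_0}\le2$. Let $\mathscr C$ be the set of $\|\cdot\|_*$-continuous curves $\mu:[0,T_0]\to\PO$ with $\mu_0=\L^O_{X_0}$ and $\|\mu_t\|_{k,\infty}\le R$. This set is convex, and it is bounded and complete for the uniform distance. For $\mu\in\mathscr C$, let $\Phi\mu$ be the killed law of \eqref{EM} with coefficients $b_t(\cdot,\mu_t),\si_t(\cdot,\mu_t)$ and initial value $X_0$. By Lemma \ref{L4}, $\Phi\mathscr C\subset\mathscr C$.

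Suppose that $\|\mu_t-\nu_t\|_*\le A\vv_t$ on $[0,T_0]$ for some $\vv\le\vv_*$. By Lemma \ref{L3},
$$\|(\Phi\mu)_t-(\Phi\nu)_t\|_*\le\tfrac12A\vv_t\le A(\vv/2)^{\exp(-\Lambda t)}.$$
Thus $\Phi$ is continuous, and by iteration
$$\sup_{t\le T_0}\|(\Phi^n\mu)_t-(\Phi^n\nu)_t\|_*\le A(2^{-n}\vv)^{\exp(-\Lambda T_0)}.$$
For any $\mu\in\mathscr C$, divide the segment from $\mu$ to $\Phi\mu$ into finitely many pieces of length at most $A\vv_*$, and apply this estimate to each piece. We see that the distance from $\Phi^n\mu$ to $\Phi^{n+1}\mu$ decays geometrically. So $\Phi^n\mu$ converges to a fixed point, which gives a solution on $[0,T_0]$.

Since $T_0$ depends only on $R$, restarting the construction yields the stated alternative. If $K'_R$ is bounded, Lemma \ref{L4} excludes blow-up.
\end{proof}

\section{Singular case: the Vlasov--Poisson system}

Let $D\subset\R^3$ be a bounded domain with $C^3$ boundary, outward unit normal $\mathbf n$ and Dirichlet Green function $G$. Let $O:=D\times\R^3$, so that $d=6$, and let $k>l>3$. For $\gamma\in\R$ and $\beta,\varsigma\ge0$, consider
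\begin{equation}\label{VP}
\begin{cases}
\pp_tf+v\cdot\nn_xf+{\rm div}_v\{(E_{f_t}-\beta v)f\}=\frac{\varsigma^2}2\Delta_vf&\text{in }(0,T)\times O,\\
f_t(x,v)=0&\text{if }x\in\pp D,\ v\cdot\mathbf n(x)<0,
\end{cases}
\end{equation}
where densities are identified with measures and
$$E_\mu(x):=\gamma\int_O\nn_xG(x,y)\,\mu(\d y,\d v).$$
For $\beta=\varsigma=0$, this is the Vlasov--Poisson system with a grounded absorbing wall. The force is repulsive for $\gamma<0$ and attractive for $\gamma>0$. Since $\gamma$ is arbitrary, the normalization $\int f_0\le1$ is no restriction. The associated killed SDE is
\begin{equation}\label{KS}
\begin{cases}
\d X_t=\1_{\{t<\tau\}}V_t\,\d t,\\
\d V_t=\1_{\{t<\tau\}}\big\{(E_{\mu_t}(X_t)-\beta V_t)\d t+\varsigma\,\d W_t\big\},
\end{cases}
\end{equation}
where $\mu_t:=\L^O_{(X_t,V_t)}$ and $\tau$ is the exit time of $X$ from $D$.

\subsection{Main result}

\begin{defn}
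A function $f\ge0$ with $\jb v^kf\in L^\infty((0,T)\times O)$ is a \emph{weak solution} of \eqref{VP} with initial value $f_0$ if
\begin{equation}\label{WF}
\int_0^T\!\!\int_Of\Big\{\pp_t+v\cdot\nn_x+(E_{f_t}-\beta v)\cdot\nn_v+\frac{\varsigma^2}2\Delta_v\Big\}\phi+\int_Of_0\,\phi(0,\cdot)=0
\end{equation}
for every $\phi\in C_c^2([0,T)\times\bar O)$ vanishing on $\{x\in\pp D,\ v\cdot\mathbf n(x)\ge0\}$.
\end{defn}

\begin{thm}\label{T3}
Let $f_0\in\PO^k$ with $k>3$, and let $T>0$ be arbitrary.
\begin{enumerate}
\item[$(1)$] For every $\mathscr F_0$-measurable initial value in $\bar O$ with $O$-distribution $f_0$, \eqref{KS} has a unique solution with bounded density on $[0,T]$.
\item[$(2)$] The density of $\mu_t$ is the unique weak solution of \eqref{VP} with initial value $f_0$.
\item[$(3)$] For every $R>0$ there exist $c,\theta>0$ such that the solutions $f,\tilde f$ with data $(f_0,\varsigma)$ and $(\tilde f_0,\tilde\varsigma)$ satisfy
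$$\sup_{t\in[0,T]}\|f_t-\tilde f_t\|_*\le c\big\{\W(f_0,\tilde f_0)+|\varsigma-\tilde\varsigma|\big\}^\theta,$$
provided $\|f_0\|_{k,\infty},\|\tilde f_0\|_{k,\infty},\varsigma,\tilde\varsigma\le R$.
\end{enumerate}
\end{thm}

No convexity, smoothness of $f_0$, compatibility condition or finiteness of the kinetic energy is required. Assertion (3) includes a rate for the vanishing noise limit.

We use the classical bounds
\begin{equation}\label{GR}
|\nn_xG(x,y)|\le\frac c{|x-y|^2},\qquad\|\nn_x^2G(x,y)\|+\|\nn_x\nn_yG(x,y)\|\le\frac c{|x-y|^3}.
\end{equation}
They follow from $0\le G(x,y)\le(4\pi|x-y|)^{-1}$ and the interior and boundary Schauder estimates \cite[Chapter 6]{GT} at scale $|x-y|$. These are applied first to $G(\cdot,y)$ and then to $\nn_xG(x,\cdot)$, both of which are harmonic off the pole and vanish on $\pp D$.

We extend $E_\mu$ to $\R^3$ as $\chi\,E_\mu\circ\pi$. Here $\pi$ is the nearest point projection onto $\bar D$, which is Lipschitz in a neighbourhood of $\bar D$, and $\chi$ is a fixed smooth cut-off supported in that neighbourhood with $\chi=1$ on $\bar D$.

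\begin{lem}\label{L5}
The coefficients of \eqref{KS} satisfy $(A_1)$ and $(A_2)$. The constant in \eqref{A2} depends only on upper bounds for $\|E_\mu\|_\infty$, $\beta$ and $\varsigma$.
\end{lem}

\begin{proof}
Let $\|\mu\|_{k,\infty}\vee\|\nu\|_{k,\infty}\le R$. Since $k>3$, the spatial densities are at most $cR$, so $\|E_\mu\|_\infty\le cR$. Two points $x,x'\in D$ are joined in $D$ by a curve of length $\varrho\le c|x-x'|$. Use the first bound in \eqref{GR} for $|y-x|\le2\varrho$, and the second along the curve for the other $y$. This gives
$$|E_\mu(x)-E_\mu(x')|\le cR\,\psi(|x-x'|).$$

Fix $x\in D$. The function $J(y):=\1_D(y)\nn_xG(x,y)$ is locally Lipschitz on $\R^3\setminus\{x\}$. By \eqref{GR} and a dyadic partition of unity, $J=\sum_{j\ge0}J_j$, where
$${\rm supp}\,J_j\subset B(x,c2^{-j}),\qquad|J_j|\le c4^j,\qquad\|\nn J_j\|\le c8^j.$$
Regard $J_j$ as a function of $(y,v)\in\R^6$. Multiply it by a partition of unity at scale $2^{-j}$, subordinate to the balls $B(z,2^{-j})$, $z\in2^{-j-1}\mathbb Z^6$. Each piece has Lipschitz constant at most $c8^j$, and only a bounded number of spatial components of $z$ occur. Since $l>3$,
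$$|(\mu-\nu)(J_j)|\le c\,8^j2^{-6j}\|\mu-\nu\|_*\sum_{v\in2^{-j-1}\mathbb Z^3}\jb v^{-l}\le c\|\mu-\nu\|_*.$$
The density bound also gives $|(\mu-\nu)(J_j)|\le cR2^{-j}$. Summing the smaller of the two bounds over $j$, we get
$$|E_\mu(x)-E_\nu(x)|\le c_R\,\psi(\|\mu-\nu\|_*).$$
These estimates are preserved by the extension. Finally, the drift has divergence $-3\beta$ and the diffusion coefficient is constant.
\end{proof}

\subsection{A global bound on the field}

The next lemma adapts the moment argument of Lions and Perthame \cite{LP}. There are two changes. Killing turns their representation of the density into an inequality with the favourable sign. Also, we take moments of the accumulated force along a path, a quantity used in \cite{Pa}, in place of moments of the velocity.

\begin{lem}\label{L6}
Let $(X,V)$ solve \eqref{KS} on $[0,T^*)$, $T^*\le T$, with $\|\mu_t\|_{k,\infty}$ locally bounded. Then $\sup_{t<T^*}\|E_{\mu_t}\|_\infty\le c$, where $c$ depends only on $D,\gamma,\beta,k,T$ and an upper bound for $\|f_0\|_{k,\infty}$.
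\end{lem}

\begin{proof}
Write $E_t:=E_{\mu_t}$, and let $(X,V)$ continue after $\tau$ according to the equation without killing, with the same field. Define
$$P_t:=1+\int_0^{t\wedge\tau}|E_s(X_s)|\d s,\qquad H_t:=\E P_t^9.$$
The function $H$ is finite, non-decreasing and at least $1$.

(a) Conditional densities. Given $W$, the process $(X,V-\varsigma W)$ solves an ordinary differential equation with a log-Lipschitz field of divergence $-3\beta$. So $(X_0,V_0)\mapsto(X_s,V_s)$ is a homeomorphism which multiplies volume by $\e^{-3\beta s}$. Let $w_s:=\varsigma\int_0^s\e^{-\beta(s-u)}\d W_u$. On $\{s<\tau\}$ we have $|V_s-w_s|\le|V_0|+P_s$. The initial value is independent of $W$. Hence, given $W$, the density of $(X_s,V_s)$ on the event $\{s<\tau,P_s\le r\}$ is at most
\begin{equation}\label{QD}
c\,\big\langle(|v-w_s|-r)^+\big\rangle^{-k}.
\end{equation}
For $r\ge1$, the integral of \eqref{QD} in $v$ is at most $cr^3$. For $r<1$, the event is empty.

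Let $Z=X_s+aV_s+\zeta$, where $a\ge0$ is a constant and $\zeta$ is a function of $W$. Let $n_j$ be the density of the measure $\E[P_s^j\1_{\{s<\tau,\,Z\in\cdot\}}|W]$. Splitting according to whether $P_s\le r$, we obtain
$$n_j\le cr^{j+3}+r^{j-9}n_9,\quad r>0,\ j\in\{0,8\}.$$
Optimizing in $r$ gives $n_j\le c\,n_9^{(j+3)/12}$, so that
\begin{equation}\label{NJ}
\E\|n_0\|_{L^4}^4+\E\|n_8\|_{L^{12/11}}^{12/11}\le cH_s.
\end{equation}
Take $Z=X_s$. Then $\E n_0$ is the spatial density of $\mu_s$. By \eqref{GR}, \eqref{NJ} and H\"older's inequality,
\begin{equation}\label{EH}
\|E_s\|_\infty\le cH_s^{1/4},\qquad H_s'=9\,\E\int_D|E_s|n_8\le c\|E_s\|_{L^{12}(D)}H_s^{11/12}.
\end{equation}
In particular, $P_s\le cH_s^{1/4}$. For every $Z$ as above, \eqref{QD} then gives $\|n_0\|_\infty\le cH_s^{3/4}$. Since $\|n_0\|_{L^1}\le1$, also $\|n_0\|_{L^{12}}\le cH_s^{3/4}$.

(b) The $L^{12}$ norm of the field. Fix $t<T^*$. Let $0\le h\in C_c^\infty(D)$ with $\|h\|_{L^{12/11}}\le1$, and put $g:=|\cdot|^{-2}*h\ge0$. Up to a constant, $\nn g$ is the Riesz transform of $h$, so $\|\nn g\|_{L^{12/11}}\le c$. By \eqref{GR} and duality,
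\begin{equation}\label{DU}
\|E_t\|_{L^{12}(D)}\le c\sup_h\E\big[g(X_t)\1_{\{t<\tau\}}\big].
\end{equation}
Let $a(u):=\int_0^u\e^{-\beta s}\d s$, which is comparable to $u$ on $[0,T]$, and define
$$Z_s:=X_s+a(t-s)V_s+\varsigma\int_s^ta(t-u)\d W_u,\quad s\in[0,t].$$
Since $a'+\beta a=1$, almost surely $Z$ is absolutely continuous with $Z_s'=a(t-s)E_s(X_s)$, and $Z_t=X_t$. As $g\ge0$,
\begin{equation}\label{REP}
\begin{split}
\E\big[g(X_t)\1_{\{t<\tau\}}\big]&\le\E\big[g(Z_{t\wedge\tau})\1_{\{0<\tau\}}\big]\\
&\le\E\big[g(Z_0)\1_{\{0<\tau\}}\big]+\int_0^ta(t-s)I_s\,\d s,
\end{split}
\end{equation}
where $I_s:=\E[|\nn g(Z_s)|\,|E_s(X_s)|\1_{\{s<\tau\}}]$. By (a), $Z_0$ has a bounded density on $\{0<\tau\}$. So the first term on the right is at most $c\|h\|_{L^1}\le c$.

We estimate $I_s$ in two ways, with $n_0$ now associated with $Z_s$. First, by (a),
$$I_s\le\|E_s\|_\infty\|\nn g\|_{L^{12/11}}\E\|n_0\|_{L^{12}}\le cH_t.$$
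Second, let $F(x,z)$ be the density of $(X_s,Z_s)$ on $\{s<\tau\}$, given $W$. By \eqref{QD}, $F\le c(t-s)^{-3}$, and $\int F(x,z)\d x=n_0(z)$. We use \eqref{GR}, $\mu_s(O)\le1$ and the elementary inequality $\||\cdot|^{-2}*u\|_\infty\le c\|u\|_\infty^{2/3}\|u\|_{L^1}^{1/3}$ to get
$$\int_D|E_s(x)|F(x,z)\d x\le c\sup_y\int\frac{F(x,z)}{|x-y|^2}\d x\le\frac{c\,n_0(z)^{1/3}}{(t-s)^2}.$$
By H\"older's inequality and \eqref{NJ}, it follows that $I_s\le c(t-s)^{-2}H_t^{1/12}$.

Insert both bounds into \eqref{DU} and \eqref{REP}, and split the integral at $u=H_t^{-1/2}$:
$$\|E_t\|_{L^{12}(D)}\le c+c\int_0^t\min\big\{uH_t,\,u^{-1}H_t^{1/12}\big\}\d u\le cH_t^{1/12}(1+\log H_t).$$
Now \eqref{EH} gives $H_t'\le cH_t(1+\log H_t)$, with $H_0=1$. So $H$ is bounded on $[0,T^*)$, and the assertion follows from \eqref{EH}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
(a) Assertions (1) and (3). The set $O$ satisfies {\bf(H)}, so Theorem \ref{T1} applies by Lemma \ref{L5}. By Lemmas \ref{L4}, \ref{L5} and \ref{L6}, $\|\mu_t\|_{k,\infty}$ stays bounded, uniformly for $\|f_0\|_{k,\infty},\varsigma\le R$. This proves (1).

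For (3), repeat step (a) in the proof of Theorem \ref{T1} with $\W(f_0,\tilde f_0)+|\varsigma-\tilde\varsigma|\le\vv^{M+1}$. Lemma \ref{L3} still applies, because the diffusion coefficients differ by $\sqrt3\,|\varsigma-\tilde\varsigma|\le KA\vv_s$.

(b) Existence in (2). Since $X$ is continuously differentiable up to $\tau$, we have $V_\tau\cdot\mathbf n(X_\tau)\ge0$ on $\{0<\tau\le T\}$. Thus the test functions in \eqref{WF} vanish at the killing point, and \eqref{WF} follows from It\^o's formula.

(c) Uniqueness in (2). Let $f$ be a weak solution, and let $E_t:=E_{f_t}$. Let $\hat f$ be the killed law of the linear SDE with this field and initial $O$-distribution $f_0$. By Lemma \ref{L4} and the argument in (b), $\jb v^k\hat f$ is bounded and $\hat f$ satisfies \eqref{WF} with the field $E_t$. It suffices to prove $f=\hat f$, since then this SDE is \eqref{KS} and (1) applies.

Let $\rho_\pp:=\dist(\cdot,\pp D)$. Take smooth functions with values in $[0,1]$ as follows: $\alpha\in C_c^\infty([0,T))$; $\chi\in C_c^\infty(\R^3)$; $g$ non-increasing, with $g=1$ near $0$ and $g=0$ on $[1,\infty)$; and $h$ with $h=0$ on $(-\infty,0]$ and $h=1$ on $[r,\infty)$. For small $\delta>0$, the function
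$$\phi:=\alpha(t)\,g(\rho_\pp/\delta)\,h(v\cdot\nn\rho_\pp)\,\chi(v)$$
is admissible in \eqref{WF}. All terms of \eqref{WF} are $O(\delta)$ except the one containing $g'$, so that term is $O(\delta)$ too. In this term, replacing $(v\cdot\nn\rho_\pp)h(v\cdot\nn\rho_\pp)$ by $(v\cdot\nn\rho_\pp)^+$ costs $O(r)$, uniformly in $\delta$. Letting $\delta\downarrow0$ and then $r\downarrow0$, for both $f$ and $\hat f$, we obtain
\begin{equation}\label{FL}
\lim_{\delta\downarrow0}\frac1\delta\int_0^T\!\!\int_O\alpha\chi\,(f+\hat f)\,|g'(\rho_\pp/\delta)|\,(v\cdot\nn\rho_\pp)^+=0.
\end{equation}

By interior elliptic regularity, $E\in L^\infty(0,T;W^{1,2}_{\rm loc}(D))$. By \cite[Lemma II.1]{DL}, the commutator of mollification with a transport operator having $L^1_tW^{1,1}_{\rm loc}$ coefficients, applied to a bounded function, tends to $0$ in $L^1_{\rm loc}$. We mollify the equation for $f-\hat f$, compose with convex approximations of $|\cdot|$, and pass to the limit. This shows that $u:=|f-\hat f|$, extended by $0$ for $t<0$, satisfies
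$$\pp_tu+v\cdot\nn_xu+{\rm div}_v\{(E_t-\beta v)u\}\le\frac{\varsigma^2}2\Delta_vu$$
in distributions on $(-\infty,T)\times O$.

Test this inequality with $\alpha(t)\{1-g(\rho_\pp/\delta)\}\chi(v/n)$, where $\chi=1$ on $B(0,1)$. By \eqref{FL} and $u\le f+\hat f$, letting $\delta\downarrow0$ gives
$$-\int_0^T\!\!\int_O\alpha'(t)\chi(v/n)\,u\le c\int_0^T\!\!\int_{O\cap\{|v|\ge n\}}u.$$
The right-hand side tends to $0$ as $n\to\infty$. Taking arbitrary non-increasing $\alpha$, we conclude that $u=0$.
\end{proof}

\section{Lipschitz case}

\subsection{Well-posedness and propagation of chaos}

We return to a general open set $O$, and take $k>l>d$.

\begin{enumerate}
\item[{\bf(B)}] There exists $K\ge1$ such that for all $t,x,y$ and $\mu,\nu\in\PO$,
\begin{align*}
&|b_t(x,\mu)-b_t(y,\nu)|+\|\si_t(x,\mu)-\si_t(y,\nu)\|\le K\{|x-y|+\W(\mu,\nu)\},\\
&|b_t(0,\mu)|+\|\si_t(0,\mu)\|\le K,\qquad(1+\|\si_t(\cdot,\mu)\|)\|\nn^2\si_t(\cdot,\mu)\|\le K.
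\end{align*}
\end{enumerate}

Let $(X^i_0,W^i)_{1\le i\le N}$ be independent copies of $(X_0,W)$, where $N\ge2$. Consider the particle system
\begin{equation}\label{PS}
\begin{split}
&\d Y^i_t=b_t(Y^i_t,\mu^N_t)\d t+\si_t(Y^i_t,\mu^N_t)\d W^i_t,\quad Y^i_0=X^i_0,\\
&\mu^N_t:=\frac1N\sum_{j=1}^N\1_{\{t<\tau(Y^j)\}}\delta_{Y^j_t}.
\end{split}
\end{equation}
For convenience, killed particles keep moving, but they no longer act on the others. Between successive killings, \eqref{PS} is an SDE with Lipschitz coefficients, so it is well-posed. Given the $O$-distributions $\mu_t$ of the solution of \eqref{E1}, let $X^i$ solve the equation for $Y^i$ with $\mu_t$ in place of $\mu^N_t$.

\begin{thm}\label{T4}
Assume {\bf(H)} and {\bf(B)}, and let $\L^O_{X_0}\in\PO^k$.
\begin{enumerate}
\item[$(1)$] Equation \eqref{E1} has a solution, which is pathwise unique and unique in law among all solutions.
\item[$(2)$] There exist $c,\theta>0$ such that $\sup_{t\le T}\E\,\W(\mu^N_t,\mu_t)\le cN^{-\theta}$.
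\item[$(3)$] Suppose that $\si_t(x,\mu)=\si_t$ and $b_t(x,\mu)=b^0_t(x)+\int_OB(x,y)\mu(\d y)$, with $B$ bounded and Lipschitz. Then
$$\E\max_{i\le N}\sup_{t\le T}|Y^i_t-X^i_t|+\sup_{t\le T}\P\big(\1_{\{t<\tau(Y^1)\}}\ne\1_{\{t<\tau(X^1)\}}\big)\le c\sqrt{\frac{\log N}N}.$$
\end{enumerate}
\end{thm}

For $\si=0$, this extends Dobrushin's mean field limit \cite{Do} to absorbing boundaries. We do not claim that the exponent in (2) is optimal.

\begin{proof}
(a) By Remark 1.1(1), {\bf(B)} implies $(A_1)$ and $(A_2)$ with constants independent of $R$. By Lemma \ref{L4}, every solution starting from an $O$-distribution in $\PO^k$ has bounded density. So (1) follows from Theorem \ref{T1}.

(b) To prove (2), let $M:=3+d/(k-d)$ and $\Lambda\ge\lambda$, with $\lambda$ from Lemma \ref{L1}. Let $U^i_t$ be the event $U_t((\vv_s)_{s\le t})$ for $X^i$. Apply Lemma \ref{L1} with $r=1$, using \eqref{EPS}, to a cover of the ball of radius $\vv_t^{-1/(k-d)}$ by unit balls. Outside this ball, use Lemma \ref{L4}. We obtain
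$$\P(U^i_t)\le c_0\vv_t,$$
with $c_0$ independent of $\Lambda$ and $\vv$. Define
$$\bar\mu^N_t:=\frac1N\sum_i\1_{\{t<\tau(X^i)\}}\delta_{X^i_t},\qquad\Xi_t:=\W(\bar\mu^N_t,\mu_t)+\Big|\frac1N\sum_i\1_{U^i_t}-\P(U^1_t)\Big|\le3.$$
The $X^i$ are independent. Covering $B(0,n)$ by cubes of side $1/n$ gives
$$\E\,\Xi_t\le c\big(n^{-1}+n^{d-k}+n^dN^{-1/2}\big),\quad n\ge1.$$
Hence $\E\Xi_t\le cN^{-\theta_0}$ for some $\theta_0>0$. Take $\vv:=N^{-\theta_0/6}$. We may assume that $N$ is large.

Let
$$\eta_i:=\inf\{s:|Y^i_s-X^i_s|\ge\vv_s\},\quad F_s:=\frac1N\#\{i:\eta_i\le s\},\quad\vartheta:=\inf\{s:F_s>\vv_s\}.$$
By \eqref{OB}, for $s<\vartheta$,
\begin{equation}\label{WN}
\W(\mu^N_s,\mu_s)\le\W(\bar\mu^N_s,\mu_s)+\vv_s+\frac1N\sum_i\1_{U^i_s}+2F_s\le(c_0+3)\vv_s+\Xi_s.
\end{equation}
So $Y^i-X^i$ satisfies the conditions of Lemma \ref{L2}, with $c\,\Xi$ in place of $\Xi$ and with $C$ independent of $\Lambda$. Fixing $\Lambda$ large, we get
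$$\E F_{t\wedge\vartheta}\le\vv_t^M+c\vv^{-3}N^{-\theta_0}\le c\vv_t^3.$$
Divide $[0,T]$ at the successive times $t_n$ at which $\vv_t$ doubles. By right continuity, $F_\vartheta\ge\vv_\vartheta$ on $\{\vartheta\le T\}$. Therefore
$$\P(\vartheta\le T)\le\sum_n\vv_{t_n}^{-1}\,\E F_{t_{n+1}\wedge\vartheta}\le c\sum_n\vv_{t_n}^2\le c\vv_T^2.$$
Together with \eqref{WN}, this gives $\E\W(\mu^N_t,\mu_t)\le c\vv_T$, which proves (2).

(c) In the setting of (3), the difference of two solutions of the equation for $X^i$ has no martingale part. So the event in \eqref{P3} is empty for a fixed $h$ with $\e^{Kh}-1\le\kappa/4$. Repeat steps (b) and (c) in the proof of Lemma \ref{L1} with this $h$ and a constant function $\delta>0$, dropping all conditions on $X^x_t$. The argument for \eqref{VOL} shows that $A_{j,\omega}$ meets every unit ball in volume at most $c\delta$. The number of intervals is bounded and $k>d$, so
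$$\P(U_t(\delta))\le c\delta,\quad\delta>0.$$

Let $U^i_t(\delta)$ be this event for $X^i$, and define
\begin{align*}
&\Delta_t:=\max_i\sup_{s\le t}|Y^i_s-X^i_s|,\qquad J_t:=\max_i\big|(\bar\mu^N_t-\mu_t)(B(X^i_t,\cdot))\big|,\\
&S_t:=\sup_{\delta>0}\Big|\frac1N\sum_i\1_{U^i_t(\delta)}-\P(U^1_t(\delta))\Big|.
\end{align*}
The events increase with $\delta$, so the Dvoretzky--Kiefer--Wolfowitz inequality gives $\E S_t\le cN^{-1/2}$. Hoeffding's inequality, conditionally on $X^i$, and a union bound give $\E J_t\le c\sqrt{N^{-1}\log N}$.

By \eqref{OB}, the proportion of indices $i$ for which exactly one of $X^i,Y^i$ is alive at time $t$ is at most $c\Delta_t+S_t$. Hence
$$\Delta_t\le c\int_0^t(\Delta_s+S_s+J_s)\d s.$$
Assertion (3) follows from Gronwall's inequality and exchangeability.
\end{proof}

\subsection{Sharpness of the assumptions}

\begin{thm}\label{T5}
In each of the following cases there are coefficients satisfying {\bf(B)}, a domain $O$ and a compactly supported initial density for which \eqref{E1} has two solutions with different $O$-distributions.
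\begin{enumerate}
\item[$(1)$] $O=(0,\infty)$, and the initial density is in $L^p$ for every $p<\infty$.
\item[$(2)$] $O\subset\R^2$ lies above the graph of a function which is H\"older continuous of every order less than $1$, and both solutions have bounded density.
\end{enumerate}
\end{thm}

\begin{proof}
Take $\si=0$ and $b(x,\mu)=(1-\mu(O))\,\omega$ for a unit vector $\omega$. For $X_0\in O$, let
$$F(r):=\P\big(X_0+s\omega\notin O\text{ for some }s\in[0,r]\big).$$
If $y_t=\int_0^tF(y_s)\d s$, then $X_0+y_t\omega$, stopped at $\pp O$, solves \eqref{E1}, and its lost mass at time $t$ is $F(y_t)$. Since $F(0)=0$, one choice is $y=0$. If
\begin{equation}\label{OS}
\int_0^1\frac{\d r}{F(r)}<\infty,
\end{equation}
the inverse of $y\mapsto\int_0^y\d r/F(r)$ is another, with $F(y_t)>0$ for $t>0$. It remains to verify \eqref{OS}.

(1) Let $\omega=-1$, and let $X_0$ have density $\frac12(\log x)^2$ on $(0,1)$. Then $F(r)\ge\frac12r(\log r)^2$ for $r\in(0,1)$. As $F$ is non-decreasing, \eqref{OS} follows.

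(2) The function $g(x):=\sum_{n\ge1}n^22^{-n}\cos(2^nx)$ is H\"older continuous of every order less than $1$, and $|g|\le6$. Let $O:=\{x_2>g(x_1)\}$ and $\omega:=(1,0)$. Let $X_0$ be uniform on $O\cap\{0<x_1<2\pi,\ x_2<7\}$. For $r_n:=\pi2^{-n}$, periodicity gives, with a constant $c>0$,
\begin{align*}
F(r_n)&\ge c\int_0^{2\pi}\{g(x+r_n)-g(x)\}^+\d x=\frac c2\int_0^{2\pi}|g(x+r_n)-g(x)|\d x\\
&\ge\frac c2\Big|\int_0^{2\pi}\{g(x+r_n)-g(x)\}\cos(2^nx)\d x\Big|=c\,n^2r_n.
\end{align*}
Since $F$ is non-decreasing and $\sum n^{-2}<\infty$, \eqref{OS} holds. The densities of both solutions are restrictions of translates of the initial density, so they are bounded.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BCLM} G. Barles, P. Cardaliaguet, O. Ley, A. Monteillet, \emph{Uniqueness results for nonlocal Hamilton--Jacobi equations,} J. Funct. Anal. 257 (2009), 1261--1287.

\bibitem{BA} N. Ben Abdallah, \emph{Weak solutions of the initial-boundary value problem for the Vlasov--Poisson system,} Math. Methods Appl. Sci. 17 (1994), 451--476.

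\bibitem{CF} L. Campi, M. Fischer, \emph{$N$-player games and mean-field games with absorption,} Ann. Appl. Probab. 28 (2018), 2188--2242.

\bibitem{Ca} J. A. Carrillo, \emph{Global weak solutions for the initial-boundary-value problems to the Vlasov--Poisson--Fokker--Planck system,} Math. Methods Appl. Sci. 21 (1998), 907--938.

\bibitem{CCHS} J. A. Carrillo, Y.-P. Choi, M. Hauray, S. Salem, \emph{Mean-field limit for collective behavior models with sharp sensitivity regions,} J. Eur. Math. Soc. 21 (2019), 121--161.

\bibitem{DL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces,} Invent. Math. 98 (1989), 511--547.

\bibitem{Do} R. L. Dobrushin, \emph{Vlasov equations,} Funct. Anal. Appl. 13 (1979), 115--123.

\bibitem{GT} D. Gilbarg, N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order,} 2nd ed., Springer, 1983.

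\bibitem{Gu} Y. Guo, \emph{Regularity for the Vlasov equations in a half space,} Indiana Univ. Math. J. 43 (1994), 255--320.

\bibitem{GSZ} Y. Guo, C.-W. Shu, T. Zhou, \emph{The dynamics of a plane diode,} SIAM J. Math. Anal. 35 (2004), 1617--1635.

\bibitem{HL} B. Hambly, S. Ledger, \emph{A stochastic McKean--Vlasov equation for absorbing diffusions on the half-line,} Ann. Appl. Probab. 27 (2017), 2698--2752.

\bibitem{Hw} H. J. Hwang, \emph{Regularity for the Vlasov--Poisson system in a convex domain,} SIAM J. Math. Anal. 36 (2004), 121--171.

\bibitem{Ka} O. Kallenberg, \emph{On the existence of universal functional solutions to classical SDE's,} Ann. Probab. 24 (1996), 196--205.

\bibitem{LP} P.-L. Lions, B. Perthame, \emph{Propagation of moments and regularity for the 3-dimensional Vlasov--Poisson system,} Invent. Math. 105 (1991), 415--430.

\bibitem{Lo} G. Loeper, \emph{Uniqueness of the solution to the Vlasov--Poisson system with bounded density,} J. Math. Pures Appl. 86 (2006), 68--79.

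\bibitem{Pa} C. Pallard, \emph{Moment propagation for weak solutions to the Vlasov--Poisson system,} Comm. Partial Differential Equations 37 (2012), 1273--1285.

\bibitem{Pf} K. Pfaffelmoser, \emph{Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data,} J. Differential Equations 95 (1992), 281--303.

\bibitem{TN} O. Tough, J. Nolen, \emph{The Fleming--Viot process with McKean--Vlasov dynamics,} arXiv:2011.11689.

\bibitem{Vi} M. Vishik, \emph{Incompressible flows of an ideal fluid with vorticity in borderline spaces of Besov type,} Ann. Sci. \'Ecole Norm. Sup. 32 (1999), 769--812.

\bibitem{W} F.-Y. Wang, \emph{Killed distribution dependent SDE for nonlinear Dirichlet problem,} arXiv preprint, June 2022.

\bibitem{We} J. Weckler, \emph{On the initial-boundary-value problem for the Vlasov--Poisson system: existence of weak solutions and stability,} Arch. Rational Mech. Anal. 130 (1995), 145--161.

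\bibitem{Yu} V. I. Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid,} Zh. Vychisl. Mat. Mat. Fiz. 3 (1963), 1032--1066.

\end{thebibliography}
\end{document}
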